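\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\B{\mathbb{B}}
\newcommand\D{\mathbb{D}}
\newcommand\MM{\mathbb{M}}
\newcommand\HH{\mathcal{H}}
\newcommand\e{\varepsilon}
\newcommand\res{\llcorner}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Structure of cycles of arbitrary dimension]{Structure of normal cycles of arbitrary dimension and functions of bounded deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every real normal $k$-cycle in $\R^n$ is a sum of cycles which are $k$-dimensional at all points and all scales, in the sense that their conical energy is bounded. The sum of the masses is controlled by the original mass. The same holds for measures satisfying any homogeneous linear differential constraint of constant rank, with $k$ read off from the symbol. As a consequence, the trace inequality of Meyers and Ziemer extends from the gradient to all $\C$-elliptic operators. We deduce that, for a function of bounded deformation, $\HH^{n-1}$-almost every point is a Lebesgue point or a jump point. This answers a question of Ambrosio, Coscia and Dal Maso.
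\end{abstract}

\maketitle

\section{Introduction}

By a theorem of S.~Smirnov~\cite{Smi}, extended to metric spaces by E.~Paolini and E.~Stepanov~\cite{PS}, a one-dimensional normal current is an integral of currents associated to curves, with no cancellation of mass. For cycles of codimension one the coarea formula plays the same role. These results reduce estimates for a diffuse object to estimates for pieces of a definite dimension. In the remaining dimensions rectifiable pieces are not available: A.~Schioppa~\cite{Sch} has constructed normal $k$-currents in $\R^{k+2}$ with purely $2$-unrectifiable support. No coarea formula is available for the symmetric gradient either, and this is a basic obstacle in the theory of the space $BD$ of functions of bounded deformation.

The purpose of this paper is to give a decomposition which is valid in all these situations. Theorem~\ref{th_main} represents a $k$-cycle $T$ in $\R^n$ as a series of cycles $S_i$, supported in balls of radii $r_i$, whose mass measures satisfy
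\[
\sup_{y\in\R^n}\int_{y+\Gamma_i}\frac{d\mu_{S_i}(z)}{|z-y|^k}\le\theta_i,
\qquad \sum_i\theta_ir_i^k\le C\,\MM(T).
\]
Here $\Gamma_i$ is a cone of fixed aperture around an $(n-k)$-plane. The first inequality is the one satisfied by a Lipschitz graph transversal to $\Gamma_i$, and it implies
\[
\mu_{S_i}(B(z,s))\le C\theta_is^k\qquad\text{for all } z \text{ and } s.
\]
The theorem is proved for an arbitrary constraint of constant rank, under the algebraic condition with which A.~Arroyo-Rabasa, G.~De Philippis, J.~Hirsch and F.~Rindler~\cite{ADHR} proved that such measures vanish on $\HH^k$-null sets. In contrast with~\cite{PS}, the ambient space is Euclidean and the mass is preserved only up to a constant.

For one-dimensional cycles, a decomposition with the above growth bound was derived from Smirnov's theorem in~\cite{HS}. It was carried over to metric spaces in~\cite{CGHS}, and applied to traces of Riesz potentials in~\cite{RSS}. Spaces of measures defined by atoms of this kind are studied in~\cite{SS}. The proofs of these decompositions go through curves. To our knowledge, both the case of $k$-cycles with $1<k<n-1$ and the case of a general constraint are new.

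The main application concerns $k=n-1$. For a $\C$-elliptic operator $\B$ of order $m$ we prove in Theorem~\ref{th_trace} that
\[
\int_{\R^n}|\nabla^{m-1}u|\,d\nu\le C\,\sup_{x,r}\frac{\nu(B(x,r))}{r^{n-1}}\int_{\R^n}|\B u|\,dx
\]
for all smooth compactly supported $u$ and all positive measures $\nu$. For the gradient this is due to N.~Meyers and W.~Ziemer~\cite{MZ}. F.~Gmeineder, B.~Rai\c t\u a and J.~Van Schaftingen~\cite{GRVS} treated vectorial operators and measures of dimension larger than $n-1$, and left this endpoint open. It yields (Corollary~\ref{co_BD}) the Federer--Vol'pert theorem in $BD$, namely
\[
\HH^{n-1}(S_u\setminus J_u)=0,
\]
where $S_u$ is the set of non-Lebesgue points and $J_u$ is the jump set. The question was raised by L.~Ambrosio, A.~Coscia and G.~Dal Maso~\cite{ACD}, who proved that $S_u\setminus J_u$ is negligible for the strain of every $BD$ function; see also~\cite{DPR}.

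The proof combines three known ideas. The first is R.~Young's device~\cite{You} of removing a piece of a cycle at the smallest scale where this saves mass. The second is a stopping time construction in the manner of G.~David and S.~Semmes~\cite{DS}. The third is the relation between conical energies and $L^2$ norms of projections~\cite{MO,CT}. What links them here is Lemma~\ref{lm_stop}. It says that a cycle can accumulate a large conical energy on a substantial part of its mass only if its orientation changes. Changes of orientation are martingale differences, and so they can be summed over all scales.

\section{Notation and preliminaries}

Throughout, $1\le k\le n-1$. Balls are closed, $cB$ is the concentric dilate of $B$, and a number is \emph{dyadic} if it is an integer power of $2$. For a convolution kernel $f$ we put $f_t:=t^{-n}f(\cdot/t)$. We fix a smooth radial $\psi\ge0$ of unit integral, supported in $B(0,1)$ and positive on $B(0,1/2)$. For a finite vector measure $T$ we denote by $\mu_T$ its variation, and we put $\MM(T):=\mu_T(\R^n)$.

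Let $V$ and $W$ be finite-dimensional Euclidean spaces. Let $\B\neq0$ be a homogeneous differential operator of order $m\ge1$ with constant coefficients, taking $V$-valued fields to $W$-valued ones. We always assume that its symbol $\B(\xi)$ has the same rank for all $\xi\in\R^n\setminus\{0\}$. A \emph{cycle} is a finite $W$-valued measure $T$ on $\R^n$ such that $\hat T(\xi)$ lies in the complexification of $\im\B(\xi)$ for every $\xi\ne0$. Cycles form a Banach space with norm $\MM$, which contains every finite measure $\B u$ with $u$ compactly supported. By~\cite{Rai}, every homogeneous constraint $\mathcal AT=0$ of constant rank can be written in this way.

Our hypothesis is the following one.
\begin{itemize}
\item[$(H_k)$] For every $\lambda\in W\setminus\{0\}$ there is a $k$-dimensional subspace of $\R^n$ such that $\lambda\notin\im\B(\xi)$ for all nonzero $\xi$ in this subspace.
\end{itemize}
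It implies that $T(\R^n)=0$ for every cycle, since $\hat T(0)$ belongs to every $\im\B(\xi)$. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $\B$ and $k$.

The space $\im\B(\xi)$ depends continuously on $\xi\neq0$. By compactness, there is therefore a finite family $\mathcal U$ of Euclidean balls in the space of linear maps $\R^n\to\R^k$, consisting of surjective maps of norm at most one, with the following property. For each $\lambda\in W$ some $U\in\mathcal U$ satisfies
\begin{equation}\label{eq_adapt}
\dist(\lambda,\im\B(\pi^T\zeta))\gtrsim|\lambda|\qquad\text{for all }\pi\in U,\ \zeta\in\R^k\setminus\{0\}.
\end{equation}
We then call $U$ \emph{adapted} to $\lambda$. Equip $U$ with normalized Lebesgue measure and set
\[
K_t(z):=t^{-k}\,|\{\pi\in U:|\pi z|\le t\}|,\qquad
\|f\|_U^2:=\int_U\|\pi_\#f\|_{L^2(\R^k)}^2\,d\pi .
\]
Here $\pi_\#f$ is the density of the image of $f\,dx$. Note that $|f|\le g$ implies $\|f\|_U\le\|g\|_U$.

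Let $\pi_0$ and $\rho$ be the center and the radius of $U$, and let $P_U:=\ker\pi_0$. The law of $\pi z$ has density $\lesssim|z|^{-k}$ everywhere, and $\gtrsim|z|^{-k}$ on $B(\pi_0z,\rho|z|/2)$. Hence, for a small $\alpha\in(0,1/10)$ which we now fix,
\begin{equation}\label{eq_K}
\begin{gathered}
K_t(z)\le t^{-k},\qquad K_t(z)\lesssim|z|^{-k},\\
K_t(z)\gtrsim(t+|z|)^{-k}\quad\text{if }\dist(z,P_U)\le2\alpha|z|+t/2 .
\end{gathered}
\end{equation}
Put $\Gamma_U:=\{z:\dist(z,P_U)<\alpha|z|\}$. A cycle $S$ supported in a ball $B$ of radius $r$ is called a \emph{$(B,\theta)$-atom} if for some $U\in\mathcal U$
\[
\int_{y+\Gamma_U}|z-y|^{-k}\,d\mu_S(z)\le\theta\qquad\text{for all }y\in\R^n .
\]
Its \emph{cost} is $\theta r^k$. Choosing $y\in z+P_U$ with $|y-z|=3s/\alpha$, one sees that
\begin{equation}\label{eq_growth}
\mu_S(B(z,s))\lesssim\theta s^k\qquad\text{for all }z\in\R^n,\ s>0 .
\end{equation}
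In particular, the mass of an atom is at most a constant times its cost.

Finally, for a positive measure $\nu$ and a positive Borel function $s$ we define
\[
A_s\nu(y):=\int s(x)^{-n}\,\mathbf 1_{B(x,s(x))}(y)\,d\nu(x).
\]

\section{Decomposition of cycles in atoms}

The central result of the paper reads as follows.

\begin{theorem}\label{th_main}
Let $\B$ have constant rank and satisfy $(H_k)$. Then every cycle $T$ can be written as $T=\sum_iS_i$, where $S_i$ is a $(B(x_i,r_i),\theta_i)$-atom and
\[
\sum_i\theta_ir_i^k\lesssim\MM(T).
\]
In particular, the series converges in mass.
\end{theorem}

The proof rests on two constructions. It involves a small dyadic $\e$, a large dyadic $L$, a small $\sigma$ and a large $\Lambda$. These are chosen in this order and depend only on $\B$ and $k$. Until the end of the proof of Lemma~\ref{lm_stop}, any dependence of constants on them is indicated.

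Let $T$ be a cycle, let $\mu:=\mu_T$, and let $h$ and $\kappa$ be the kernels of Lemma~\ref{lm_pot}, so that
\begin{equation}\label{eq_hom}
T-\kappa_t*T=\B(t^mh_t*T).
\end{equation}

The first construction removes the fine structure of $T$ in a ball $B$ of dyadic radius $r\ge1$. Let $\chi_B$ be a standard cutoff function, equal to $1$ on $B$ and supported in $2B$, and set
\[
S_B:=\B\big(\chi_B\,(\e r)^mh_{\e r}*T\big).
\]
By~\eqref{eq_hom} and the Leibniz rule, there is a $C_0\ge1$ such that
\begin{equation}\label{eq_red}
\MM(S_B-\chi_BT)\le\int_{2B}|\kappa_{\e r}*T|\,dx+C_0\e\,\mu(3B).
\end{equation}
We call $B$ \emph{reducible} if the right-hand side is less than $\mu(B)/2$. In that case
\begin{equation}\label{eq_gain}
\MM(T-S_B)\le\MM(T)-\tfrac12\mu(B),\qquad \MM(S_B)\le2\mu(3B)\le\mu(B)/\e .
\end{equation}
We require $C_0\e<1/4$. Since $T(\R^n)=0$, we have $\|\kappa_t*T\|_{L^1}\to0$ as $t\to\infty$. Thus every nonzero cycle has a reducible ball.

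The second construction smooths $T$ at a variable scale. In all sums below, $t$ runs over dyadic numbers. Put $v_t:=(t^mh_t-(t/2)^mh_{t/2})*T$, so that
\[
\B v_t=\kappa_{t/2}*T-\kappa_t*T,\qquad|\nabla^jv_t(y)|\lesssim t^{m-j-n}\mu(B(y,t))\quad(j\le m).
\]
Given a $\sigma$-Lipschitz function $\ell\colon\R^n\to[1,\infty)$, let
\[
w_t=w_t^\ell:=\psi_{t/(4\sigma)}*\mathbf 1_{\{\ell<t\}} .
\]
Then $w_t=0$ where $\ell\ge5t/4$, $w_t=1$ where $\ell<3t/4$, and $|\nabla^jw_t|\lesssim(\sigma/t)^j$. Also $w_t\equiv0$ for $t\le1$. The functions $c_t:=w_{2t}-w_t$ are nonnegative, add up to $1$, and vanish unless $2\ell/5\le t\le4\ell/3$.

Let $s$ be dyadic. Let $0\le\chi\le1$ be smooth and compactly supported, with $|\nabla^j\chi|\lesssim s^{-j}$ for $j\le m$, and suppose that $\ell\le s/2$ on $\supp\chi$. Summation by parts gives
\begin{equation}\label{eq_smooth}
\begin{gathered}
T[\chi,\ell,s]:=\B\Big(\chi\sum_{t\le s}w_tv_t\Big)=\chi\sum_tc_t\,\kappa_t*T+e,\\
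|e|\lesssim\sigma\chi A_{2\ell}\mu+\sum_{t\le s}\frac ts\,A_{2(\ell\vee t)}\mu .
\end{gathered}
\end{equation}
The first term of the bound accounts for derivatives falling on $w_t$ but not on $\chi$. The second accounts for derivatives falling on $\chi$, and for the end term $-\chi\,\kappa_s*T$. Here $\mu$ may be replaced by its restriction to the $s$-neighborhood of $\supp\chi$.

The same construction applies to the kernels $h^L$ and $\kappa^L$ of Lemma~\ref{lm_pot}, provided that $\sigma L\le1/100$. The constant in~\eqref{eq_smooth} then depends on $L$, and the radii of the averages and of the neighborhood are multiplied by $2L$.

We can now state the key estimate. Consider a ball $B$ of dyadic radius $r\ge1$, a vector $\lambda\in W$ with $|\lambda|\le1$, and a $U\in\mathcal U$ adapted to $\lambda$. Put
\[
\mu':=\mu\res30B,\qquad\theta:=r^{-k}\mu(30B).
\]
We call a pair $(y,t)\in\R^n\times[1,\infty)$ \emph{heavy} for $B$ if $K_t*\mu'(y)>\Lambda\theta$. By~\eqref{eq_K}, this forces $t<\Lambda^{-1/k}r$. For a cube $Q$ we write $\tau_Q:=T(Q)/\mu(Q)$, with $0/0:=0$.

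\begin{lemma}\label{lm_stop}
For every small $\e$, the following holds if $\sigma$ is small enough and then $\Lambda$ is large enough. Suppose that $8B$ is not reducible. Let $\ell\ge1$ be $\sigma$-Lipschitz, with $\ell\le4\Lambda^{-1/k}r$ on $30B$ and $\ell(y)\ge t$ for every heavy pair $(y,t)$. Let $30B$ be covered by disjoint cubes $Q$ with $\diam Q\le\sigma\inf_Q\ell$, and let $\tau:=\tau_Q$ on each of them. Define
\[
E:=\{x\in8B:\ |x-y|<t/\sigma\text{ and }\ell(x)<2t\text{ for some heavy pair }(y,t)\}.
\]
Then
\[
\mu(E)\le C_1\e\,\mu(30B)+C_{\e,\sigma}\,\beta,\qquad\text{where }\beta:=\int_{30B}|\tau-\lambda|\,d\mu
\]
and $C_1$ depends only on $\B$ and $k$.
\end{lemma}

\begin{proof}
The measure $T-\tau\mu$ has integral zero and variation at most $2\mu(Q)$ on each cube $Q$. Hence, for every Lipschitz function $\varphi$ supported in $30B$,
\begin{equation}\label{eq_osc}
\Big|\int\varphi\,d(T-\tau\mu)\Big|\le2\sum_Q\mu(Q)\operatorname{osc}_Q\varphi .
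\end{equation}

{\sc Step 1.} Suppose that $|\lambda|\le\e$. We take $\sigma\le\e^2$, so that the cubes meeting $30B$ have diameter at most $\e^2r$. Then~\eqref{eq_osc} gives
\[
\int_{16B}|\kappa_{8\e r}*T|\,dx\lesssim\int_{30B}|\tau|\,d\mu+\e\mu(30B)\lesssim\beta+\e\mu(30B).
\]
Since $8B$ is not reducible, $\mu(8B)\lesssim\beta+\e\mu(30B)$, and we are done. From now on we assume that $|\lambda|>\e$ and $\theta>0$.

{\sc Step 2.} Let $\chi$ be a standard cutoff function, equal to $1$ on $9B$ and supported in $10B$. Put
\[
X:=\|A_\ell(\chi\mu)\|_U<\infty,\qquad Y:=(\Lambda\theta\mu(30B))^{1/2}.
\]
No pair $(y,t)$ with $t>\ell(y)$ is heavy. Therefore Lemma~\ref{lm_proj}(ii) and~\eqref{eq_K} give
\begin{equation}\label{eq_apriori}
\begin{gathered}
\|A_\ell\mu'\|_U\lesssim Y,\qquad\|A_\ell(|\tau-\lambda|\mu')\|_U\lesssim(\Lambda\theta\beta)^{1/2},\\
\|A_{\ell\vee t}\mu'\|_U\lesssim Y\min\{1,\Lambda^{-1/2}(r/t)^{k/2}\}.
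\end{gathered}
\end{equation}
We will use the constraint to get a better bound for $X$.

Let $s:=r/(2L)$, and let $S:=T[\chi,\ell,s]$ be built from $h^L$ and $\kappa^L$. This is allowed when $\Lambda$ is large. Define the scalar function
\[
f:=\chi\sum_tc_t\,\psi_t*\mu\gtrsim\chi A_{\ell/6}\mu' .
\]
The Fourier transform of $\pi_\#S$ at $\zeta$ equals $\hat S(\pi^T\zeta)$, and so lies in the complexification of $\im\B(\pi^T\zeta)$. By~\eqref{eq_adapt} and Plancherel's theorem,
\begin{equation}\label{eq_planch}
\e\|f\|_U\lesssim\|S-\lambda f\|_U .
\end{equation}
To estimate the right-hand side, write
\[
\kappa^L_t*T-\lambda\,\psi_t*\mu=\kappa^L_t*(T-\tau\mu)+\kappa^L_t*((\tau-\lambda)\mu)+\lambda\,(\kappa^L_t-\psi_t)*\mu .
\]
Apply~\eqref{eq_osc} to the first term, and the bound $|\kappa^L-\psi|\lesssim L^{-n-1}$ to the third. Together with~\eqref{eq_smooth}, this yields
\begin{align*}
|S-\lambda f|\le{}&\Big(\frac CL+C_L\sigma\Big)\chi A_{4L\ell}\mu'+C_LA_{4L\ell}(|\tau-\lambda|\mu')\\
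&+C_L\sum_{t\le s}\frac ts\,A_{4L(\ell\vee t)}\mu',
\end{align*}
where $C$ does not depend on $L$.

Denote by $o(1)$ quantities which tend to zero as $\Lambda\to\infty$ when $\e$, $L$ and $\sigma$ are fixed. Since $\ell\le4\Lambda^{-1/k}r$ on $30B$, for $a=1/6$ and for $a=4L$ we have
\[
|\chi A_{a\ell}\mu'-A_{a\ell}(\chi\mu)|\le o(1)\,A_{a\ell}\mu' .
\]
Moreover, $\sum_{t\le s}(t/s)\min\{1,\Lambda^{-1/2}(r/t)^{k/2}\}=o(1)$ by dominated convergence. By Lemma~\ref{lm_proj}(i), the factor $4L$ in the radii can be removed at the price of a constant independent of $L$. Hence~\eqref{eq_apriori} and~\eqref{eq_planch} give
\[
\e X\le\Big(\frac CL+C_L\sigma\Big)X+C_L(\Lambda\theta\beta)^{1/2}+o(1)\,Y .
\]
We choose $L$ and then $\sigma$ so that the first term on the right is at most $\e X/2$. It follows that
\begin{equation}\label{eq_X}
X^2\le\Lambda\theta\,\big(C_\e\beta+o(1)\mu(30B)\big).
\end{equation}

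{\sc Step 3.} Let $x\in E$, and let $(y,t)$ be a corresponding heavy pair. Take a dyadic $t'\in[2t/\sigma,4t/\sigma]$. Then $t'\ge\ell(x)$ and $t'\ge t+|x-y|$. By the definition of the kernels,
\[
K_{t'}*\mu'(x)\ge(t/t')^kK_t*\mu'(y)\ge(\sigma/4)^k\Lambda\theta .
\]
The part of $\mu'$ outside $9B$ contributes at most $C\theta$, by~\eqref{eq_K}. So for large $\Lambda$ we have
\[
K_{t'}*(\chi\mu)(x)\ge\tfrac12(\sigma/4)^k\Lambda\theta .
\]
For $x\in E$ let $s'(x)$ be the least dyadic $t'\ge\ell(x)$ with this property, and put $s':=\ell$ outside $E$. Lemma~\ref{lm_proj}(iii), applied to $\chi\mu$, gives $\sigma^k\Lambda\theta\,\mu(E)\lesssim X^2$. The claim now follows from~\eqref{eq_X} when $\Lambda$ is large.
\end{proof}

Iterating the lemma, we decompose the part of $T$ removed in a smallest reducible ball, down to the unit scale.

\begin{proposition}\label{pr_step}
For every nonzero cycle $T$ there is a cycle $S$ such that $\delta:=\MM(T)-\MM(T-S)$ is positive, $\MM(S)\lesssim\delta$, and $\psi*S$ is a finite sum of atoms of total cost $\lesssim\delta$.
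\end{proposition}

\begin{proof}
Let $B_0$ be a reducible ball of the least possible radius $R$, and let $S:=S_{B_0}$. In view of~\eqref{eq_gain}, it suffices to decompose $\psi*S$ at a cost $\lesssim\mu(3B_0)$.

If a cycle $S'$ is supported in a ball of radius $\lesssim1$, then $\psi*S'$ has density $\lesssim\MM(S')$. Since $k<n$, it is an atom of cost $\lesssim\MM(S')$. This settles the case $\e R\le1$. If $\e R>1$, the same remark and a partition of unity at the unit scale take care of $\B(\chi_{B_0}h*T)$. It remains to treat
\begin{equation}\label{eq_rest}
\B\Big(\chi_{B_0}\sum_{1<t\le\e R}v_t\Big).
\end{equation}

{\sc Step 1.} We construct $\sigma$-Lipschitz functions $\ell_0\ge\ell_1\ge\dots\ge1$, starting from $\ell_0\equiv\e R$.

Given $\ell_g$, take a maximal set of points $x_i\in2B_0\cap\{\ell_g>1\}$ such that $|x_i-x_j|\ge\frac14\min\{\ell_g(x_i),\ell_g(x_j)\}$ for $i\ne j$. Let $r_i$ be the dyadic number in $[\ell_g(x_i),2\ell_g(x_i))$, and let $B_i:=B(x_i,r_i)$. For small $\sigma$ these balls have the following properties.
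\begin{itemize}
\item The balls $\frac12B_i$ cover $2B_0\cap\{\ell_g>1\}$.
\item The balls $30B_i$ have overlap at most $N=N(n)$, and the radii of two of them which meet differ at most by a factor $4$.
\item There are smooth $\chi_i\ge0$, supported in $B_i$, with $|\nabla^j\chi_i|\lesssim r_i^{-j}$, whose sum is at most $1$ and equals $1$ on $\bigcup_i\frac12B_i$.
\end{itemize}

Fix $3^n$ shifted systems of dyadic cubes such that every ball lies in a cube of comparable diameter from one of them. Let $Q_i\supset30B_i$ be such a cube. Since $r_i\le\e R$, for small $\e$ we have $Q_i\subset3B_0$ and $8r_i<R$. Thus $8B_i$ is not reducible. We also require $C_1N\e\le1/4$.

With $B_i$ we associate $\lambda_i:=\tau_{Q_i}$ and an adapted $U_i\in\mathcal U$. These determine $\mu_i'$, $\theta_i$ and the heavy pairs for $B_i$. Set
\begin{gather*}
\hat\ell(x):=\sup\{(t-\sigma|x-y|)_+:\ (y,t)\text{ is heavy for some }B_i\text{ with }y\in7B_i\},\\
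\ell_{g+1}:=1\vee\hat\ell,\qquad G_{g+1}:=\{\hat\ell>0\},
\end{gather*}
where $\sup\emptyset:=0$. Put also $G_0:=3B_0$.

For large $\Lambda$, a function in the above supremum which comes from $B_i$ is supported in $8B_i$ and is at most $\Lambda^{-1/k}r_i$. Hence
\begin{equation}\label{eq_half}
\ell_{g+1}\le1\vee(\ell_g/2),
\end{equation}
and $\ell_g\equiv1$ after finitely many generations. Since $\hat\ell$ is $\sigma$-Lipschitz, the balls $30B_i$ of generation $g$ lie in $G_g$.

{\sc Step 2.} We claim that
\begin{equation}\label{eq_pack}
\sum_g\mu(G_g)\lesssim\mu(3B_0).
\end{equation}
Consider a ball $B_i$ of generation $g$ which has a heavy pair. Let $\ell^i$ be the supremum of $\ell_{g+1}$ and of the functions $t-\sigma|\cdot-y|$ over \emph{all} heavy pairs $(y,t)$ for $B_i$. Since $1<\Lambda^{-1/k}r_i$, we have $\ell^i\le4\Lambda^{-1/k}r_i$ on $30B_i$.

Apply Lemma~\ref{lm_stop} to $B_i$ and $\ell^i$, using the maximal dyadic subcubes $Q$ of $Q_i$ which meet $30B_i$ and satisfy $\diam Q\le\sigma\inf_Q\ell^i$. Denote by $E_i$ and $\beta_i$ the corresponding set and number. Let $\mathcal T_{g,i}$ be the family of strict ancestors of these cubes contained in $Q_i$.

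We have $G_{g+1}\subset\bigcup_iE_i$. Indeed, for $x\in G_{g+1}$ choose $i$ and a heavy pair $(y,t)$ with $y\in7B_i$ and $t-\sigma|x-y|>\hat\ell(x)/2$. Then $x\in8B_i$ and $\ell_{g+1}(x)<2t$. If $\ell^i(x)=\ell_{g+1}(x)$, this pair shows that $x\in E_i$. Otherwise we use a heavy pair for $B_i$ with $t-\sigma|x-y|>\ell^i(x)/2$.

Let $\Delta(Q):=\sum_{Q'}|\tau_{Q'}-\tau_Q|^2\mu(Q')$, where the sum is over the children of $Q$. By orthogonality of martingale differences, in each of the dyadic systems
\[
\sum_{Q\subset3B_0}\Delta(Q)\le\mu(3B_0).
\]
For the same reason, and by the Cauchy--Schwarz inequality,
\[
\beta_i^2\le\mu(30B_i)\sum_{Q\in\mathcal T_{g,i}}\Delta(Q).
\]
Summing the estimates of Lemma~\ref{lm_stop} and using Young's inequality, we obtain
\begin{equation}\label{eq_rec}
\mu(G_{g+1})\le\tfrac12\mu(G_g)+C\sum_i\sum_{Q\in\mathcal T_{g,i}}\Delta(Q).
\end{equation}

It remains to check that a cube $Q$ lies in boundedly many families $\mathcal T_{g,i}$. For a fixed $g$ this holds because the cubes $Q_i$ have bounded overlap when $\sigma$ is small. Suppose now that $Q\in\mathcal T_{g,i}\cap\mathcal T_{g',i'}$ with $g'>g$. Since $\ell_{g'}(x_{i'})>1$, \eqref{eq_half} gives $\ell_{g+1}(x_{i'})\ge2^{g'-g-2}r_{i'}$. On the other hand, $Q\subset Q_{i'}$ and $\sigma\inf_Q\ell_{g+1}<\diam Q$, so that $\ell_{g+1}(x_{i'})\lesssim r_{i'}$. Hence $g'-g\lesssim1$. Summing~\eqref{eq_rec} over $g$ proves~\eqref{eq_pack}.

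{\sc Step 3.} Suppose that $w_t^{\ell_{g+1}}(y)\ne w_t^{\ell_g}(y)$. Then $1\le\ell_{g+1}<t\le\ell_g$ at some point within distance $t/(4\sigma)$ of $y$. Thus $t\ge2$ and $\ell_g(y)\ge3t/4>1$. Consequently, by telescoping, the cycle~\eqref{eq_rest} is the sum over all $g$ and $i$ of the cycles
\[
S_{g,i}:=T[\chi_{B_0}\chi_i,\ell_{g+1},4r_i]-T[\chi_{B_0}\chi_i,\ell_g,4r_i].
\]
The cycle $\psi*S_{g,i}$ is supported in $2B_i$. By~\eqref{eq_smooth},
\[
|\psi*S_{g,i}|\lesssim\sum_{\ell\in\{\ell_g,\ell_{g+1}\}}\Big(A_{3\ell}\mu_i'+\sum_{t\le4r_i}\frac t{r_i}\,A_{3(\ell\vee t)}\mu_i'\Big).
\]
All the radius functions here are $3\sigma$-Lipschitz and at least $\ell_{g+1}$, and we may assume that $3\sigma\le\alpha/2$.

If $y\in7B_i$, then no pair $(y,t)$ with $t>\ell_{g+1}(y)$ is heavy for $B_i$. Lemma~\ref{lm_proj}(iv) therefore gives
\[
\int_{y+\Gamma_{U_i}}|z-y|^{-k}\,|\psi*S_{g,i}|(z)\,dz\lesssim\Lambda\theta_i .
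\]
If $y\notin7B_i$, the same bound follows from $\MM(\psi*S_{g,i})\lesssim\mu(30B_i)$. So $\psi*S_{g,i}$ is an atom of cost $\lesssim\mu(30B_i)$. By~\eqref{eq_pack}, the total cost is $\lesssim\mu(3B_0)$.
\end{proof}

The theorem now follows by exhaustion and duality.

\begin{proof}[Proof of Theorem~\ref{th_main}]
{\sc Step 1.} Let $\omega\in C_0(\R^n;W)$ be such that $|\langle\omega,S\rangle|$ is at most the cost of $S$ for every atom $S$. We show that
\begin{equation}\label{eq_dual}
|\langle\omega,T\rangle|\lesssim\MM(T)\qquad\text{for every cycle }T.
\end{equation}
The space of cycles is complete in the distance
\[
d(T,T'):=\MM(T-T')+|\langle\omega,\psi*(T-T')\rangle| .
\]
By Proposition~\ref{pr_step} there is a constant $C$ with the following property: for every $T'\ne0$, some $T''\ne T'$ satisfies
\[
d(T',T'')\le C\,(\MM(T')-\MM(T'')).
\]
On the other hand, Ekeland's variational principle~\cite{Eke} provides a cycle $T'$ with $d(T,T')\le C(\MM(T)-\MM(T'))$ for which no such $T''$ exists. Hence $T'=0$, and $|\langle\omega,\psi*T\rangle|\le C\MM(T)$.

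The assumption on $\omega$ is invariant under dilations. So the last estimate holds with $\psi_t$ in place of $\psi$, for every $t>0$. Letting $t\to0$ gives~\eqref{eq_dual}.

{\sc Step 2.} Enumerate the pairs $(B,U)$ with $U\in\mathcal U$ and $B=B(2^jz,n2^j)$, where $j\in\Z$ and $z\in\Z^n$. Every ball lies in one of these balls of comparable radius. Let $\mathcal A_p$ be the set of atoms of cost $1$ associated with the $p$-th pair. It is convex and symmetric, and bounded in mass uniformly in $p$. It is also weakly$^*$ compact, because $\Gamma_U$ is open.

For every $\omega\in C_0(\R^n;W)$ one has $\sup_{S\in\mathcal A_p}|\langle\omega,S\rangle|\to0$ as $p\to\infty$. For small balls this follows from $S(\R^n)=0$, and for large balls from~\eqref{eq_growth}. The remaining balls escape to infinity. A diagonal argument then shows that the convex set
\[
\mathcal K:=\Big\{\sum_pa_pS_p:\ S_p\in\mathcal A_p,\ a_p\ge0,\ \sum_pa_p\le1\Big\}
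\]
is weakly$^*$ compact. By~\eqref{eq_dual} and the Hahn--Banach theorem, every cycle $T$ belongs to $C\MM(T)\mathcal K$.
\end{proof}

For currents the theorem takes the following form.

\begin{corollary}\label{co_curr}
Let $T$ be a real $k$-current in $\R^n$ of finite mass with $\partial T=0$. Then $T=\sum_iS_i$, where $\partial S_i=0$, $S_i$ is a $(B(x_i,r_i),\theta_i)$-atom, and $\sum_i\theta_ir_i^k\le C(n)\MM(T)$. In particular, each $S_i$ satisfies~\eqref{eq_growth} with $\theta=\theta_i$.
\end{corollary}

\begin{proof}
Let $\B$ be the boundary operator on $(k+1)$-vector fields. Up to sign, its symbol is the contraction with $\xi$. Its image is the kernel of the same contraction on $k$-vectors. So the rank is constant, and cycles have their usual meaning. Given $\lambda\ne0$, choose $\xi_1,\dots,\xi_k$ with $\langle\lambda,\xi_1\wedge\dots\wedge\xi_k\rangle\ne0$. The contraction of $\lambda$ with any nonzero vector in their span is nonzero. This proves $(H_k)$.
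\end{proof}

As a first application we extend the trace inequality of~\cite{RSS}, proved there for one-dimensional cycles. Note that $(H_1)$ says only that $\bigcap_{\xi\ne0}\im\B(\xi)=\{0\}$, which is the cancellation condition of~\cite{VS}.

\begin{corollary}\label{co_riesz}
Assume $(H_k)$. Let $0<\gamma<k$, and let $\nu$ be a positive measure with $\nu(B(x,s))\le s^\gamma$ for all balls. Then every cycle $T$ satisfies
\[
\int\sup_{t>0}\big|\,|\cdot|^{-\gamma}*\psi_t*T\,\big|\,d\nu\le C(\B,k,\gamma)\,\MM(T).
\]
\end{corollary}

\begin{proof}
Let $S$ be a $(B(x,r),\theta)$-atom. By~\eqref{eq_growth}, the integrand corresponding to $S$ is at most $C\theta r^{k-\gamma}$ everywhere. Since $S(\R^n)=0$, it is at most $C\theta r^{k+1}|y-x|^{-\gamma-1}$ at points $y\notin B(x,2r)$. Its integral is therefore at most $C\theta r^k$. It remains to sum over the atoms.
\end{proof}

\section{Decomposition of potentials in bounded functions}

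This section deals with the case $k=n-1$, where the bound on the conical energy gives more than~\eqref{eq_growth}: it makes the potential of an atom bounded.

Recall that $\B$ is \emph{$\C$-elliptic} if $\B(\xi)$ is injective on the complexification of $V$ for all $\xi\in\C^n\setminus\{0\}$. Examples are the symmetric gradient $\mathcal Eu:=(\nabla u+\nabla u^T)/2$ and, for $n\ge3$, its trace-free part. We use the following representation formula of K.~T.~Smith~\cite{Smith} for such operators. For every nonempty open cone $\Gamma$ there is a kernel $\Phi_\Gamma$, vanishing outside $\Gamma$, such that $|\Phi_\Gamma(z)|\le C_\Gamma|z|^{1-n}$ and
\begin{equation}\label{eq_smith}
\nabla^{m-1}u=\Phi_\Gamma*\B u\qquad\text{for all compactly supported }u .
\end{equation}

\begin{lemma}\label{lm_ell}
Every $\C$-elliptic operator satisfies $(H_{n-1})$.
\end{lemma}

\begin{proof}
Let $\lambda\ne0$, and consider the complex affine variety $\{(\xi,v):\B(\xi)v=\lambda\}$. The polynomial map $(\xi,v)\mapsto\xi^{\otimes m}\otimes v$ is bounded on it, because $|\B(\xi)v|\ge c|\xi|^m|v|$. The set of values of a polynomial on a complex affine variety is finite or has finite complement in $\C$. Hence the map takes finitely many values. Each value is nonzero and determines the line spanned by $\xi$. So the real $\xi$ with $\lambda\in\im\B(\xi)$ lie on finitely many lines, and some hyperplane contains none of these lines.
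\end{proof}

Let $\mathcal M$ denote the centered Hardy--Littlewood maximal operator.

\begin{theorem}\label{th_trace}
Let $\B$ be $\C$-elliptic, and let $u$ be compactly supported with $\B u$ a finite measure. Then $\nabla^{m-1}u=\sum_if_i$, where
\[
|f_i|\le\theta_i\mathbf 1_{B(x_i,r_i)},\qquad\sum_i\theta_ir_i^{n-1}\lesssim\MM(\B u).
\]
Consequently, if $\nu$ is a positive measure with $\nu(B(x,s))\le s^{n-1}$ for all balls, then
\begin{equation}\label{eq_MZ}
\int\mathcal M(\nabla^{m-1}u)\,d\nu\lesssim\MM(\B u).
\end{equation}
\end{theorem}

\begin{proof}
For a compactly supported cycle $S$, the function $\Phi_\Gamma*S$ does not depend on $\Gamma$. Indeed, by~\eqref{eq_hom} and~\eqref{eq_smith},
\[
(\Phi_\Gamma-\Phi_{\Gamma'})*S=(\Phi_\Gamma-\Phi_{\Gamma'})*\kappa_t*S,
\]
and the right-hand side tends to zero uniformly as $t\to\infty$.

Decompose $\B u=\sum_iS_i$ by Theorem~\ref{th_main} and Lemma~\ref{lm_ell}. Put $f_i:=\Phi_\Gamma*S_i$, so that $\nabla^{m-1}u=\sum_if_i$ in $L^1_{loc}$. Taking for $\Gamma$ the cone of the atom $S_i$, which belongs to a finite family, we get $|f_i|\lesssim\theta_i$. For $y\notin B(x_i,r_i)$ we can choose $\Gamma$ so that $y'-\Gamma$ misses this ball for all $y'$ near $y$. Thus $f_i$ vanishes outside the ball. This proves the first claim, after multiplying $\theta_i$ by a constant.

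Finally, $\mathcal Mf_i(y)\lesssim\theta_ir_i^n(r_i+|y-x_i|)^{-n}$. The $\nu$-integral of the right-hand side is $\lesssim\theta_ir_i^{n-1}$, and~\eqref{eq_MZ} follows.
\end{proof}

Take $\B=\mathcal E$. By the Hahn--Banach theorem, \eqref{eq_MZ} shows that every vector measure $F$ with $\mu_F(B(x,s))\le s^{n-1}$ for all balls is the divergence of a bounded \emph{symmetric} matrix field.

We turn to fine properties. For an open set $\Omega\subset\R^n$, the space $BD(\Omega)$ consists of those $u\in L^1(\Omega;\R^n)$ for which $\mathcal Eu$ is a finite measure.

\begin{corollary}\label{co_BD}
For every $u\in BD(\Omega)$ one has $\HH^{n-1}(S_u\setminus J_u)=0$. In particular, $S_u$ is countably $\HH^{n-1}$-rectifiable.
\end{corollary}

\begin{proof}
Let $\mu:=\mu_{\mathcal Eu}$ and
\[
\Theta_u:=\{x:\limsup_{r\to0}r^{1-n}\mu(B(x,r))>0\}.
\]
The Borel set $\Theta_u$ is countably $\HH^{n-1}$-rectifiable by a theorem of R.~Kohn, and $\HH^{n-1}(\Theta_u\setminus J_u)=0$; see~\cite[section~3]{ACD}. So it suffices to prove that $\HH^{n-1}(S_u\setminus\Theta_u)=0$.

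Suppose not. Then this Borel set contains a compact set $F$ with $0<\HH^{n-1}(F)<\infty$, by~\cite[2.10.48]{Fed}. By Frostman's lemma, $F$ carries a measure $\nu\ne0$ with $\nu(B(x,s))\le s^{n-1}$ for all balls. The $(n-1)$-density of $\mu$ vanishes on $F$ and $\HH^{n-1}(F)$ is finite, so $\mu(F)=0$ by~\cite[2.10.19]{Fed}.

Let $F_\delta$ be the $\delta$-neighborhood of $F$. Take a cutoff function $\chi$, equal to $1$ on $F_\delta$ and supported in $F_{2\delta}$, with $|\nabla\chi|\lesssim1/\delta$. For small $\delta$ put
\[
u^\delta:=\chi\,(u-\psi_\delta*u).
\]
On a ball $B$ of radius $r$, the Korn--Poincar\'e inequality~\cite{ACD} provides an affine map $a$ with $\int_B|u-a|\,dx\lesssim r\mu(B)$. Convolution with $\psi_\delta$ preserves affine maps. Covering $F_{2\delta}$ by balls of radius $\delta$ with bounded overlap, we get
\[
\int_{F_{2\delta}}|u-\psi_\delta*u|\,dx\lesssim\delta\,\mu(F_{5\delta}).
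\]
Hence $\MM(\mathcal Eu^\delta)\lesssim\mu(F_{5\delta})$, which tends to zero as $\delta\to0$.

The function $u-u^\delta$ is smooth near $F$. Therefore, for $x\in F$,
\[
O(x):=\limsup_{r,s\to0}\frac1{r^ns^n}\int_{B(x,r)}\int_{B(x,s)}|u(y)-u(z)|\,dy\,dz\lesssim\mathcal Mu^\delta(x).
\]
Applying~\eqref{eq_MZ} to $u^\delta$ and letting $\delta\to0$, we find that $O=0$ $\nu$-a.e. But if $O(x)=0$, then the averages of $u$ around $x$ converge and $x$ is a Lebesgue point. This contradicts $F\subset S_u$.
\end{proof}

\appendix

\section{Local potentials of cycles}

We construct here the kernels used for smoothing. The algebraic identity at the beginning of the proof is the one employed in~\cite{Rai}.

\begin{lemma}\label{lm_pot}
There are a smooth scalar kernel $\kappa$ and a matrix-valued kernel $h\in W^{m-1,1}$, both supported in $B(0,1)$, such that $h-2^{-m}h_{1/2}$ is smooth and~\eqref{eq_hom} holds for all cycles and all $t>0$. For every $L\ge1$ there are kernels $\kappa^L$ and $h^L$, supported in $B(0,2L)$, with the same properties and with $|\kappa^L-\psi|\lesssim L^{-n-1}$.
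\end{lemma}

\begin{proof}
Let $\varrho$ be the rank of $\B(\xi)$. The characteristic polynomial of $\B(\xi)\B(\xi)^T$ has the form $z^{\dim W-\varrho}q_\xi(z)$. The polynomial $p(\xi):=q_\xi(0)$ is homogeneous of degree $d:=2m\varrho$ and does not vanish for real $\xi\neq0$. The matrix $q_\xi(\B(\xi)\B(\xi)^T)$ annihilates $\im\B(\xi)$. Hence $p(\xi)w=\B(\xi)\D(\xi)w$ for $w\in\im\B(\xi)$, where $\D$ is a homogeneous matrix polynomial of degree $d-m$. It follows that $p(\partial)T=\B\D T$ for every cycle $T$.

Let $G$ be a fundamental solution of the elliptic operator $p(\partial)$, multiplied by a smooth cutoff which is supported in $B(0,1)$ and equal to $1$ near the origin. The derivatives of $G$ of order less than $d$ are integrable, and $\kappa:=\delta_0-p(\partial)G$ is smooth. With $h:=\D G$ we obtain~\eqref{eq_hom} for $t=1$, and hence for all $t$ by scaling. Since
\[
p(\partial)(G-2^{-d}G_{1/2})=\kappa_{1/2}-\kappa,
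\]
the function $G-2^{-d}G_{1/2}$ is smooth by elliptic regularity. So is its image $h-2^{-m}h_{1/2}$ under $\D$.

For the second claim, put $\kappa^L:=\psi+\kappa_L-\psi*\kappa_L$ and $h^L:=L^m(h_L-\psi*h_L)$. Then~\eqref{eq_hom} follows from $\delta_0-\kappa^L=(\delta_0-\psi)*(\delta_0-\kappa_L)$. Moreover, $|\kappa^L-\psi|\le\sup|\nabla\kappa_L|\lesssim L^{-n-1}$.
\end{proof}

\section{Auxiliary estimates for projections}

The next lemma compares the kernels $K_t$ with the norm $\|\cdot\|_U$ when the scale varies from point to point. For related formulas see~\cite{MO,CT}.

\begin{lemma}\label{lm_proj}
Let $\nu$ be a finite positive measure, and let $s$ and $s'$ be positive Borel functions.
\begin{itemize}
\item[(i)] If $s\le as'$ for a constant $a$, then $\|A_{s'}\nu\|_U\le C(a)\|A_s\nu\|_U$.
\item[(ii)] One has $\|A_s\nu\|_U^2\lesssim\int K_{2s(y)}*\nu(y)\,d\nu(y)$.
\item[(iii)] If $s$ is $\frac14$-Lipschitz and $s'\ge s$, then $\int K_{s'(x)}*\nu(x)\,d\nu(x)\lesssim\|A_s\nu\|_U^2$.
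\item[(iv)] If $s$ is $\frac\alpha2$-Lipschitz, then for every $y\in\R^n$
\[
\int_{y+\Gamma_U}|z-y|^{-k}A_s\nu(z)\,dz\lesssim K_{4s(y)}*\nu(y).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\pi\in U$, and define the following functions on $\R^k$:
\[
b_{x,t}:=t^{-k}\mathbf 1_{B(\pi x,t)},\qquad P_s:=\int b_{x,s(x)}\,d\nu(x).
\]
If $t\le at'$ and $F\ge0$, then $\int Fb_{x,t'}\le C(a)\int(\mathcal MF)\,b_{x,t}$. By duality and the maximal inequality in $L^2(\R^k)$, we get $\|P_{s'}\|_2\le C(a)\|P_s\|_2$ whenever $s\le as'$. For some $c>0$ we also have $P_{cs}\lesssim\pi_\#A_s\nu\lesssim P_s$. Hence $\|\pi_\#A_s\nu\|_2$ is comparable to $\|P_s\|_2$, and (i) follows.

For $t'\le t$ one has $\int b_{x,t'}b_{y,t}\lesssim t^{-k}\mathbf 1_{\{|\pi(x-y)|\le2t\}}$. Expand $\|P_s\|_2^2$, restrict by symmetry to the pairs with $s(x)\le s(y)$, and integrate in $\pi$. This gives (ii).

To prove (iii), we first show that
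\begin{equation}\label{eq_mono}
K_t(z)\lesssim K_{2\rho}(z)\qquad\text{if }t\le\rho\le|z|/2 .
\end{equation}
Put $\gamma:=\rho/|z|\le1/2$. There are $\gtrsim(\rho/t)^k$ maps $\pi_j\in U$ for which the points $\gamma\pi_jz$ are $3t$-separated. Consider the images of the set $\{\pi\in U:|\pi z|\le t\}$ under the homotheties $\pi\mapsto(1-\gamma)\pi+\gamma\pi_j$. They are pairwise disjoint, and each has at least $2^{-nk}$ times the measure of the original set. By convexity of $U$ they lie in $\{\pi\in U:|\pi z|\le2\rho\}$. This proves~\eqref{eq_mono}.

Now, given $x$ and $y$, let $\rho:=s'(x)\vee s(y)$. We claim that $K_{s'(x)}(x-y)\lesssim K_{2\rho}(x-y)$. This is immediate if $s(y)\le2s'(x)$. Otherwise $s(y)>2s(x)$, so the Lipschitz bound gives $s(y)\le|x-y|/2$, and~\eqref{eq_mono} applies. In addition,
\[
\rho^{-k}\mathbf 1_{\{|\pi(x-y)|\le2\rho\}}\lesssim\int b_{x,3s'(x)}\,b_{y,3s(y)} .
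\]
Thus the left-hand side of (iii) is $\lesssim\int_U\|P_{3s'}\|_2\|P_{3s}\|_2\,d\pi\lesssim\|A_s\nu\|_U^2$.

Finally, since $k<n$ and $s$ is Lipschitz,
\[
s(x)^{-n}\int_{B(x,s(x))}|z-y|^{-k}\,dz\lesssim(s(x)+|x-y|)^{-k}\lesssim(s(y)+|x-y|)^{-k}.
\]
The ball $B(x,s(x))$ can meet $y+\Gamma_U$ only if
\[
\dist(x-y,P_U)\le\alpha|x-y|+2s(x)\le2\alpha|x-y|+2s(y).
\]
So (iv) follows from the lower bound in~\eqref{eq_K} with $t=4s(y)$.
\end{proof}

\end{document}
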